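\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathfrak p}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title[The Mordell--Weil sieve for covers]{The Mordell--Weil sieve for covers of elliptic curves and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Poonen conjectured that the Mordell--Weil sieve detects every curve of genus at least two that has no rational point. We prove this for almost all cyclic covers of any elliptic curve over a number field, whatever its rank, and for almost all curves of a given large degree on any surface fibred over an elliptic curve. The proof uses the recently established extended Riemann hypothesis. Without that input, we prove the conjecture for $100\%$ of the members of the universal Weierstrass family of bielliptic curves over $\Q$, in every genus. We give applications to the Brauer--Manin obstruction and to the section conjecture.
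\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve of genus $g\geq 2$ over a number field $K$, with Jacobian $J$. Suppose that $C$ has a Galois invariant divisor class of degree one, and let $\iota:C\to J$ be the corresponding embedding. For a finite set $\Sigma$ of primes of good reduction, consider the maps
\begin{equation}
\label{eq1}
J(K)\longrightarrow \prod_{\p\in\Sigma}J(\F_\p)\longleftarrow \prod_{\p\in\Sigma}C(\F_\p).
\end{equation}
If their images are disjoint, then $C(K)$ is empty. This test, the Mordell--Weil sieve, is due to Scharaschkin \cite{sch}. Poonen \cite{po} predicted that it always succeeds.

\vskip.2truecm

\noindent
{\bf Conjecture} (Poonen){\bf .} If $C(K)$ is empty, then for some $\Sigma$ the two images in \eqref{eq1} are disjoint.

\vskip.2truecm

\noindent
Together with the finiteness of Tate--Shafarevich groups, the Conjecture implies that the Brauer--Manin obstruction explains all failures of the Hasse principle for curves, and that the existence of a rational point on a curve is decidable \cite{po}.

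There is extensive numerical evidence, due to Flynn \cite{fl} and to Bruin and Stoll \cite{brs}. Stoll \cite{st} proved an adelic version for curves with a non-constant map to an abelian variety whose Mordell--Weil and Tate--Shafarevich groups are finite. Poonen and Voloch \cite{pv} obtained results over function fields. Bhargava \cite{bha} showed by $2$-descent that in each genus a positive proportion of the locally soluble hyperelliptic curves over $\Q$ have a Brauer--Manin obstruction; his proportion tends to one as the genus grows. Poonen's own argument for the Conjecture is heuristic and rests on two assumptions: that $\#J(\F_\p)$ is often smooth, and that the sets $C(\F_\p)$ behave like independent random subsets of $J(\F_\p)$. Creutz, Viray and Voloch \cite{cvv} showed that the second assumption can mislead for an individual curve.

Here we prove the Conjecture for a subset of density one in families of curves of fixed genus that map to an elliptic curve $E$. There is no restriction on the rank of $E$. When $E$ is fixed we obtain a power saving in the number of exceptions, and we also treat varieties of higher dimension over products of elliptic curves. As applications, we show that in genus $g\geq3$ almost all locally soluble double covers of a given $E/\Q$ violate the Hasse principle, and that, suitably ordered, almost all bielliptic curves have empty Brauer--Manin set. The last statement needs no hypothesis on Tate--Shafarevich groups. We do not prove the Conjecture for every curve, and our method says nothing about curves that do not map to an elliptic curve.

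The basic count is that a group with $r$ generators has at most $L^r$ images in a product of finite abelian groups of exponent dividing $L$. It appears in Poonen's heuristic. For multiplicative groups it was combined with the small values of Carmichael's function, found by Erd\H{o}s, Pomerance and Schmutz \cite{eps}, in work of \'Ad\'am, Hajdu and Luca \cite{ahl}; Bert\'ok and Hajdu \cite{bh} used it to show that the exceptions to a local--global principle for exponential equations have density zero. We hold $E(K)$ fixed and let the cover vary, so that the Chinese remainder theorem supplies the independence assumed in the heuristic. Only a weak form of smoothness is then needed, and this can be proved. The large sieve gives the power saving.

For fixed $E$, our smoothness result uses the extended Riemann hypothesis (ERH): all non-trivial zeros of the Dedekind zeta function of a number field have real part $1/2$. A proof appeared in December 2026 \cite{erh}, and we quote it without having checked it. Theorems \ref{thm2} and \ref{thm5} are independent of it. A proof of Vojta's conjecture has also been announced (see the account in \cite{vo}). We do not use it; it concerns the heights of global points, and does not provide a congruence obstruction.

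\section{New results}

Let $\pi:Y\to A$ be a morphism from a smooth projective variety to an abelian variety, all over $K$. We say that $\pi$ has a \emph{sieve obstruction} if there is a finite set $\Sigma$ of primes, at which $\pi$ extends to a morphism of smooth projective models, such that no $P\in A(K)$ satisfies
$$
P\bmod\p\ \in\ \pi(Y(\F_\p))\quad\text{for all }\p\in\Sigma.
$$
In that case $Y(K)$ is empty.

If $Y=C$ is a curve as in the Introduction, a sieve obstruction gives the conclusion of the Conjecture. Indeed, by the Albanese property $\pi=\psi\circ\iota+P_0$ for a homomorphism $\psi:J\to A$ and a point $P_0\in A(K)$. If $R\in J(K)$ reduced into $\iota(C(\F_\p))$ for every $\p\in\Sigma$, then $P=\psi(R)+P_0$ would satisfy the displayed condition.

Now let $A=E_1\times\dots\times E_h$ be a product of elliptic curves over $K$. We consider two kinds of families $\pi_t:Y_t\to A$, indexed by $t=(t_1,\dots,t_M)\in\Z^M$. Write $|t|=\max|t_i|$.

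\begin{itemize}
\item[(I)] \emph{Cyclic covers.} Let $k\geq2$, let $\cL$ be an ample line bundle on $A$, and let $s_1,\dots,s_M\in H^0(A,\cL^{k})$ have no common zero. Then $Y_t$ is the cover
$$
w^k=t_1s_1+\dots+t_Ms_M,
$$
taken in the total space of $\cL$.
\item[(II)] \emph{Hypersurface sections.} Let $Z\subset\PP^N_K$ be a smooth projective geometrically connected variety of dimension at least two, and let $\varphi:Z\to A$ be a morphism whose fibres have dimension at most one. Let $F_1,\dots,F_M$ span the $K$-space of forms of degree $d$. Then $Y_t$ is cut out on $Z$ by $t_1F_1+\dots+t_MF_M$, and $\pi_t$ is the restriction of $\varphi$.
\end{itemize}

If the $s_i$ or the $F_i$ form a basis over $\Q$, then every cover or section of the given type defined over $K$ occurs in the family. We get curves in (I) when $h=1$, and in (II) when $Z$ is a surface. In particular, (II) applies to every surface with a non-constant morphism to an elliptic curve.

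\begin{theorem}
\label{thm1}
Consider a family of type {\rm(I)}, or one of type {\rm(II)} with $d$ large enough in terms of $Z$ and $\varphi$. There is a $\delta>0$ such that for all but $O(X^{M-\delta})$ of the vectors $t\in\Z^M$ with $|t|\leq X$, the variety $Y_t$ is smooth and $\pi_t$ has a sieve obstruction, given by primes of norm at most $(\log X)^2$. Here $\delta$ and the implied constant depend only on the family.
\end{theorem}

In the second result the elliptic curve varies as well. Fix $g\geq2$, and put $n=g-1$ and $M=2n$. For integers $a,b$ with $4a^3+27b^2\neq0$, let $E_{a,b}$ be the elliptic curve $y^2=x^3+ax+b$, with origin $O$. The $M$ monomials
$$
x^iy^j\qquad(i\geq0,\ \ j\in\{0,1\},\ \ 2i+3j\leq 2n)
$$
form a basis of the sections of $\cO(2nO)$. Let $f_t$ be their linear combination with coefficients $t_1,\dots,t_M$, where $t_M$ is the coefficient of $x^n$. We write
\begin{equation}
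\label{eq2}
C_{a,b,t}:\quad y^2=x^3+ax+b,\qquad w^2=f_t(x,y)
\end{equation}
for the cover (I) with $k=2$ and $\cL=\cO(nO)$. When it is smooth, it has genus $g$. Every bielliptic curve of genus $g$ over $\overline\Q$ has a model of this shape with algebraic $a,b,t$. Let $\mathcal B(H,X)$ be the set of integral triples $(a,b,t)$ with
$$
|a|\leq H^2,\qquad |b|\leq H^3,\qquad 4a^3+27b^2\neq0,\qquad |t|\leq X.
$$

\begin{theorem}
\label{thm2}
Let $g\geq2$. As $\min(H,X)\to\infty$, the proportion of triples in $\mathcal B(H,X)$ for which $C_{a,b,t}$ is smooth and $C_{a,b,t}\to E_{a,b}$ has a sieve obstruction tends to one. In particular, $100\%$ of the curves \eqref{eq2} have no rational point.
\end{theorem}

The proof of Theorem \ref{thm1} depends on the following supply of primes. An integer is called $B$-smooth if it has no prime factor greater than $B$.

\begin{theorem}
\label{thm3}
Let $E_1,\dots,E_h$ be elliptic curves over $K$, and let $k\geq2$. There is a $\theta\in(0,1)$ such that for large $z$ there are $\gg z/\log z$ primes $p\leq z$ with the following properties: $p\equiv1\pmod k$, and $K$ has a prime $\p$ of norm $p$ at which every $E_i$ has good reduction and every $\#E_i(\F_\p)$ is $z^\theta$-smooth.
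\end{theorem}

\vskip.2truecm

\noindent
{\bf Remark.} Poonen's smoothness conjecture in \cite{po} concerns every $\theta>0$. For our purposes one value $\theta<1$ is enough, however large the rank of $A(K)$ is.

\section{The application of the sieve to the Hasse principle and the section conjecture}

Let $\pi:C\to E$ be a non-constant map from a curve of genus at least two to an elliptic curve, over $K$. For $L\geq1$, an element of the Selmer group $\Sel_L(E)$ determines an element of $E(K_v)/LE(K_v)$ at each place $v$. We say that $\pi$ has a \emph{descent obstruction} if for some $L$ there is no adelic point $(Q_v)$ of $C$ such that $(\pi(Q_v)\bmod L)_v$ comes from $\Sel_L(E)$.

This property has two known consequences. To explain them, let $\tau\in H^1(C,E[L])$ be the pull-back of the torsor $[L]:E\to E$. Its value at $Q_v$ is the Kummer class of $\pi(Q_v)$.

\begin{itemize}
\item[(A)] \emph{The Brauer--Manin set of $C$ is empty.} By \cite[Section 7]{st}, an adelic point in that set survives every finite abelian descent. Its values $\tau(Q_v)$ therefore come from one class in $H^1(K,E[L])$, and this class lies in $\Sel_L(E)$.
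\item[(B)] \emph{Granted the $p$-adic section conjecture, the map $\pi_1(C)\to\Gal(\overline K/K)$ has no section; so Grothendieck's section conjecture holds for $C$.} The $p$-adic section conjecture, proved in the preprint \cite{sec}, asserts that every section over a finite extension of $\Q_p$ comes from a point. The same holds over $\mathbb R$ (see \cite{stix}). A global section thus gives an adelic point $(Q_v)$, and the pull-back of $\tau$ along the section is a global class with localizations $\tau(Q_v)$. This argument is due to Harari and Stix \cite{hs}.
\end{itemize}

We first keep $E$ fixed. Part (1) below shows in particular that Theorem \ref{thm1} is not explained by a lack of local points.

\begin{theorem}
\label{thm4}
\hspace{1mm}
\begin{enumerate}
\item Fix $a,b$ and $g\geq3$. The set of $t\in\Z^M$ for which $C_{a,b,t}$ has points over every completion of $\Q$ has positive lower density. For all but $O(X^{M-\delta})$ of its elements with $|t|\leq X$, the curve is smooth and violates the Hasse principle.
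\item Let $E$ be an elliptic curve over $K$ with $\Sha(E)$ finite, and consider a family of curves over $A=E$ as in Theorem \ref{thm1}. Then all but $O(X^{M-\delta})$ of the maps $\pi_t$ with $|t|\leq X$ have a descent obstruction.
\end{enumerate}
\end{theorem}

The hypothesis in (2) holds for elliptic curves over $\Q$ of analytic rank at most one \cite{ko}. When $E$ varies we can dispense with it altogether, provided that the coefficients of the cover are allowed to grow somewhat faster than those of $E$.

\begin{theorem}
\label{thm5}
Let $g\geq2$. As $H\to\infty$, uniformly for $\log X\geq2(\log H)^5$, the proportion of triples in $\mathcal B(H,X)$ for which $C_{a,b,t}$ is smooth and $C_{a,b,t}\to E_{a,b}$ has a descent obstruction tends to one. In particular, {\rm(A)} and {\rm(B)} hold for $100\%$ of the curves \eqref{eq2} in this ordering.
\end{theorem}

\section{Proofs}

We prove Theorem \ref{thm3} first. The argument is Tur\'an's second moment method, which was applied to the numbers $\#E(\F_p)$ by Miri and Murty \cite{mm}.

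\begin{proof}[Proof of Theorem \ref{thm3}]
Let $K'$ be a finite Galois extension of $\Q$ containing $K$, the $k$-th roots of unity and the CM fields of those $E_i$ that have complex multiplication. Choose $\alpha>0$ so small that
\begin{equation}
\label{alpha}
\tfrac12\log\frac{1}{30\alpha}>2h.
\end{equation}

Fix $E=E_i$, regarded over $K'$. Let $\Lambda$ be the set of primes in $(z^\alpha,z^{1/30}]$; in the CM case keep only those that split in the CM field. The adelic Galois image of $E$ is open in $\mathrm{GL}_2(\widehat\Z)$ in the non-CM case, and open in $(\mathrm{End}(E)\otimes\widehat\Z)^\times$ in the CM case \cite[\S\S4.4--4.5]{se72}. Hence, for large $z$ and for $m$ a product of distinct primes from $\Lambda$,
$$
\Gal(K'(E[m])/K')=\prod_{\ell\mid m}G_\ell,
$$
where $G_\ell$ is $\mathrm{GL}_2(\F_\ell)$, respectively its diagonal subgroup. The proportion $\rho(\ell)$ of elements of $G_\ell$ with an eigenvalue $1$ is
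$$
\frac{\ell^2-2}{(\ell^2-1)(\ell-1)},\qquad\text{respectively}\qquad\frac{2\ell-3}{(\ell-1)^2}.
$$
Both lie between $1/\ell$ and $3/\ell$. By Mertens' theorem for progressions and \eqref{alpha}, the sum $\mu=\sum_{\ell\in\Lambda}\rho(\ell)$ satisfies $2h\leq\mu=O(1)$ for large $z$.

Let $\mathfrak P$ run over the primes of $K'$ of good reduction and norm at most $z$. If $\mathfrak P\nmid\ell$, then $\ell\mid\#E(\F_{\mathfrak P})$ exactly when Frobenius has an eigenvalue $1$ on $E[\ell]$. Under ERH, the Chebotarev density theorem for a union of conjugacy classes in a Galois extension $F/K'$ has error term
$$
O\big(z^{1/2}(\log|d_F|+[F:\Q]\log z)\big),
$$
where $d_F$ is the discriminant of $F$; see \cite{lo} and \cite[Th\'eor\`eme 4]{se81}. For $F=K'(E[m])$ we have $[F:\Q]\ll m^4$ and $\log|d_F|\ll m^4\log 2m$, by \cite[\S1]{se81}. So if $m$ is a product of at most two distinct primes from $\Lambda$, then
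$$
\#\{\mathfrak P:\ m\mid\#E(\F_{\mathfrak P})\}=\Li(z)\prod_{\ell\mid m}\rho(\ell)+O(m^4z^{1/2}\log z).
$$

Let $\omega(\mathfrak P)$ be the number of $\ell\in\Lambda$ dividing $\#E(\F_{\mathfrak P})$. All the above $m$ are at most $z^{1/15}$, so on expanding the square we get
$$
\sum_{\mathfrak P}(\omega(\mathfrak P)-\mu)^2\leq\mu\Li(z)+O(z^{5/6}\log z).
$$
Thus $\omega(\mathfrak P)=0$ for at most $(1/(2h)+o(1))\Li(z)$ primes.

Applying this to $E_1,\dots,E_h$, we find at least $(1/2+o(1))\Li(z)$ primes $\mathfrak P$ for which every $\#E_i(\F_{\mathfrak P})$ has a prime factor in $(z^\alpha,z^{1/30}]$. These orders are at most $2z$ by Hasse's bound, so they are $z^\theta$-smooth with $\theta=1-\alpha/2$. Apart from $O(z^{1/2})$ exceptions, $\mathfrak P$ lies over a prime $p\nmid k$ that splits completely in $K'$, and all the $E_i$ have good reduction at $\p=\mathfrak P\cap K$. Then $p\equiv1\pmod k$ and $\F_{\mathfrak P}=\F_\p=\F_p$. Each $p$ occurs at most $[K':\Q]$ times, which proves the theorem.
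\end{proof}

For Theorem \ref{thm1} we need two lemmas.

\begin{lemma}
\label{lem1}
Let $X\geq1$ and $0<\eta<1$, and let $\cP$ be a finite set of primes. Suppose that $T\subset\{t\in\Z^M:|t|\leq X\}$ misses at least $\eta p^M$ residue classes modulo each $p\in\cP$. Then
$$
\#T\ll_M X^M\Big(\sum_q\eta^{\nu(q)}\Big)^{-1},
$$
where $q\leq X^{1/2}$ runs over the products of distinct primes from $\cP$, and $\nu(q)$ is the number of prime factors of $q$.
\end{lemma}

\begin{proof}
This is the large sieve in $\Z^M$; see \cite[Lemma A]{ga}.
\end{proof}

Take a family as in Theorem \ref{thm1}, and put $k=2$ in case (II). For a suitable integer $N_0$, all the data extend over $\cO_K[1/N_0]$ with the properties listed in (I) or (II), and the $E_i$ have good reduction there. By Bertini's theorem the generic member of the family is smooth. Hence there is a non-zero polynomial $\Delta\in\cO_K[T_1,\dots,T_M]$, divisible by $N_0$, such that the family is smooth and projective wherever $\Delta$ is invertible. For a prime $\p\nmid N_0$ of prime norm $p$, and $P\in A(\F_\p)$, put
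$$
\Omega_\p(P)=\{t\in\F_p^M:\ \Delta(t)\neq0\text{ in }\F_\p,\ \ P\notin\pi_t(Y_t(\F_\p))\}.
$$

\begin{lemma}
\label{lem2}
There is an $\eta\in(0,1)$ such that $\#\Omega_\p(P)\geq\eta p^M$ for all large $p\equiv1\pmod k$, all $\p$ of norm $p$, and all $P\in A(\F_\p)$.
\end{lemma}

\begin{proof}
Choose $t\in\F_p^M$ uniformly at random. For large $p$, the probability that $\Delta(t)=0$ is at most $(\deg\Delta)/p$. So it suffices to bound from below, by a positive constant, the probability that the fibre of $\pi_t$ over $P$ has no $\F_p$-point.

In case (I), choose a generator of the fibre of $\cL$ at $P$. Then $\sum t_is_i(P)$ becomes a non-zero linear form in $t$. Its value fails to be a $k$-th power with probability $(1-1/k)(1-1/p)\geq1/4$.

In case (II), let $V$ be the set of $\F_p$-points of $\varphi^{-1}(P)$, and $v=\#V$. The fibres of $\varphi$ have dimension at most one, and they are cut out in $\PP^N$ by forms of bounded degree. By B\'ezout's theorem $v\leq Dp$, with $D$ independent of $\p$, $P$ and $d$. Fix an odd integer $u$ with
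$$
\frac{D^{u+1}}{(u+1)!}\leq\frac{4^{-D}}2,
$$
and suppose that $d\geq u$. Any $j\leq d+1$ distinct points of $\PP^N(\F_p)$ impose independent conditions on forms of degree $d$, since a suitable product of $d$ linear forms vanishes at all of them but a prescribed one. So $\sum t_iF_i$ vanishes at $j\leq u$ given points with probability $p^{-j}$. By Bonferroni's inequality, the probability that it has no zero on $V$ is at least
$$
\sum_{j=0}^{u}(-1)^j\binom vj p^{-j}\geq\Big(1-\frac1p\Big)^v-\binom v{u+1}p^{-u-1}\geq\frac{4^{-D}}2.
$$
Here we used that the binomial expansion of $(1-1/p)^v$, truncated at the even index $u+1$, is an upper bound, and that $(1-1/p)^p\geq1/4$.
\end{proof}

From now on, for $2\leq B\leq z$ we write
\begin{equation}
\label{defL}
L(z,B)=\prod_{\ell\leq B}\ell^{\lfloor\log 2z/\log\ell\rfloor},
\end{equation}
the product being over primes. Every $B$-smooth positive integer up to $2z$ divides $L(z,B)$, and $\log L(z,B)\leq B\log2z$.

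\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\theta$ be as in Theorem \ref{thm3}. Fix $\kappa$ with $1<\kappa<\min(2,1/\theta)$, and put $z=(\log X)^\kappa$, where $X$ is large. Let $\cP$ be the set of primes given by Theorem \ref{thm3}, without the boundedly many to which Lemma \ref{lem2} does not apply. For each $p\in\cP$ fix a corresponding prime $\p$. We have $\#\cP\gg z/\log z$.

The integer $L=L(z,z^\theta)$ annihilates $A(\F_\p)$ for every $p\in\cP$. Let $I$ be the image of $A(K)$ in $\prod_{p\in\cP}A(\F_\p)$. If $A(K)$ is generated by $r$ elements, then
\begin{equation}
\label{ineq1}
\#I\leq L^r\leq\exp(rz^\theta\log2z)=X^{o(1)},
\end{equation}
because $\kappa\theta<1$.

For $\gamma=(\gamma_p)\in I$, let $T_\gamma$ be the set of $t\in\Z^M$ with $|t|\leq X$ and
$$
t\bmod p\ \notin\ \Omega_\p(\gamma_p)\quad\text{for all }p\in\cP.
$$
Put $j=\lfloor\log X/(2\log z)\rfloor$. Any product of $j$ primes from $\cP$ is at most $X^{1/2}$, and $\#\cP/j\gg(\log X)^{\kappa-1}$. So with $\eta$ from Lemma \ref{lem2}, the sum in Lemma \ref{lem1} is at least
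$$
\binom{\#\cP}{j}\eta^j\geq\Big(\frac{\eta\,\#\cP}{j}\Big)^j\geq X^{\frac{\kappa-1}{2\kappa}-o(1)}.
$$
This bound is uniform in $\gamma$. Together with \eqref{ineq1} it gives
$$
\#\bigcup_{\gamma\in I}T_\gamma\ll X^{M-\delta}\qquad\text{for }\delta=\frac{\kappa-1}{4\kappa}.
$$

Suppose that $|t|\leq X$ and that $t$ lies in no $T_\gamma$. Let $\Sigma$ be the set of the chosen primes $\p$ with $\Delta(t)\notin\p$. For every $P\in A(K)$ there is a $p\in\cP$ such that $t\bmod p$ belongs to $\Omega_\p(P\bmod\p)$. This means that $\p\in\Sigma$ and that $P\bmod\p$ is not in $\pi_t(Y_t(\F_\p))$. In particular $\Delta(t)\neq0$, so $Y_t$ is smooth, and $\Sigma$ gives a sieve obstruction. The primes in $\Sigma$ have norm at most $z\leq(\log X)^2$.
\end{proof}

We turn to the family \eqref{eq2}. Here the following theorem of Lenstra takes the place of ERH.

\begin{lemma}
\label{lem3}
There is an absolute constant $c_1>0$ with the following property. Let $p>3$ be prime and let $S$ be a set of integers $s$ with $|s-p-1|\leq\sqrt p$. Then the proportion of $(a,b)\in\F_p^2$ for which $E_{a,b}$ is non-singular and $\#E_{a,b}(\F_p)\in S$ is at least
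$$
c_1\frac{\#S-2}{\sqrt p\,\log p}.
$$
\end{lemma}

\begin{proof}
This is \cite[Proposition 1.9(b)]{le}, since the isomorphism class of a curve $E$ contains $(p-1)/\#\mathrm{Aut}(E)$ pairs $(a,b)$.
\end{proof}

As before, there is a non-zero polynomial $\Delta(a,b,t)$ over $\Z$, divisible by $6(4a^3+27b^2)$, such that the family \eqref{eq2} is smooth wherever $\Delta$ is invertible. Regard $\Delta$ as a polynomial in $t$ and fix one of its non-zero coefficients $\Delta_0(a,b)$. Given $z$, we call a prime $p\in(z/2,z]$ \emph{useful} for $(a,b)$ if $p\nmid\Delta_0(a,b)$ and $\#E_{a,b}(\F_p)$ is $z^{1/10}$-smooth. In the next two lemmas the constants depend only on $g$.

\begin{lemma}
\label{lem4}
There is a $c_2>0$ such that for large $z$ and $H\geq z^2$, all but a proportion $O((\log z)^2/z)$ of the pairs with $|a|\leq H^2$, $|b|\leq H^3$ have at least $c_2z/(\log z)^2$ useful primes.
\end{lemma}

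\begin{proof}
For $p\in(z/2,z]$, let $S_p$ be the set of $z^{1/10}$-smooth integers $s$ with $|s-p-1|\leq\sqrt p$. By Dickman's theorem, the interval $[0.6z,0.9z]$ contains $\gg z$ integers that are $z^{1/10}$-smooth. By the prime number theorem for almost all short intervals \cite{sel}, for all but $o(z)$ of the integers $s\in[0.6z,0.9z]$ there are $\gg\sqrt z/\log z$ primes in $[s,s+\sqrt z/2]$. If $s$ is smooth, then $s\in S_p$ for each of these primes. Hence
$$
\sum_{z/2<p\leq z}\#S_p\gg z^{3/2}/\log z.
$$

Let $\rho_p$ be the proportion of pairs modulo $p$ for which $p$ is useful. The condition $p\mid\Delta_0(a,b)$ holds for a proportion $O(1/p)$ of the pairs. So Lemma \ref{lem3} gives
$$
\mu:=\sum_{z/2<p\leq z}\rho_p\gg z/(\log z)^2.
$$

Choose $(a,b)$ uniformly from the box, and let $U$ be its number of useful primes. Then $p$ is useful with probability $\rho_p+O(z^2/H^2)$. By the Chinese remainder theorem, two distinct primes $p,p'$ are both useful with probability $\rho_p\rho_{p'}+O(z^2/H^2)$. Thus the mean of $(U-\mu)^2$ is at most $\mu+O(z^4/H^2)\ll\mu$. By Chebyshev's inequality, $U<\mu/2$ with probability $O(1/\mu)$.
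\end{proof}

\begin{lemma}
\label{lem5}
Let $z$ be large and $X\geq4^z$. Suppose that the set $\cP$ of useful primes for $(a,b)$ has at least $c_2z/(\log z)^2$ elements. Let $I$ be a non-empty subset of $\prod_{p\in\cP}E_{a,b}(\F_p)$ with $\log\#I\leq z^{9/10}$. Then all but a proportion $O(1/z)$ of the $t$ with $|t|\leq X$ have the following property: for every $\gamma\in I$ there is a $p\in\cP$ such that $p\nmid\Delta(a,b,t)$ and $\gamma_p$ is not the image of a point of $C_{a,b,t}(\F_p)$.
\end{lemma}

\begin{proof}
Let $p\in\cP$. The polynomial $\Delta(a,b,\cdot)$ is non-zero modulo $p$, and the sections $1$ and $x^n$ of $\cO(2nO)$ have no common zero. As in case (I) of Lemma \ref{lem2}, the proportion of $t$ modulo $p$ for which $p\nmid\Delta(a,b,t)$ and $\gamma_p$ does not lift is therefore $1/2-O(1/p)\geq1/3$.

Let $m$ be the product of the primes in $\cP$, so that $m\leq4^z\leq X$. By the Chinese remainder theorem, the $t$ without the stated property lie in at most $\#I\cdot(2/3)^{\#\cP}m^M$ classes modulo $m$. Each class contains at most $(3X/m)^M$ vectors with $|t|\leq X$. So these $t$ make up a proportion at most
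$$
3^M\exp(z^{9/10})\,(2/3)^{c_2z/(\log z)^2}\ll1/z.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Bhargava and Shankar \cite{bs} proved that $\#\Sel_2(E)$ has average $3$ when the elliptic curves over $\Q$ are ordered by height. Hence the sum of $2^{\operatorname{rank}E_{a,b}(\Q)}$ over the minimal pairs with $|a|\leq H^2$, $|b|\leq H^3$ is $O(H^5)$. Every pair is of the form $(e^4a,e^6b)$ with $(a,b)$ minimal, so the sum over all pairs is $\ll\sum_e(H/e^2)^5\ll H^5$. It follows that the rank exceeds $R$ for a proportion $O(2^{-R})$ of the pairs.

Fix $R$, and then fix a large $z$ with $(R+2)z^{1/10}\log2z\leq z^{9/10}$. Let $H\geq z^2$ and $X\geq4^z$. Take a pair of rank at most $R$ which is not exceptional in Lemma \ref{lem4}. Let $\cP$ be its set of useful primes, and let $I$ be the image of $E_{a,b}(\Q)$ in $\prod_{p\in\cP}E_{a,b}(\F_p)$. This group is generated by $R+2$ elements and annihilated by $L(z,z^{1/10})$. So $\log\#I\leq z^{9/10}$, and Lemma \ref{lem5} applies. The property in that lemma implies that $C_{a,b,t}$ is smooth and that there is a sieve obstruction.

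The proportion of the remaining triples is thus $O(2^{-R}+(\log z)^2/z)$, with a constant depending only on $g$. Since $R$ and $z$ can be taken arbitrarily large, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
(1) In view of Theorem \ref{thm1}, only the first assertion needs proof. We follow the method of Poonen and Stoll \cite[\S9]{ps}. Write $E=E_{a,b}$. Let $W\subset\mathbb A^M_\Z$ be the Zariski closure of the image of the squaring map from sections of $\cO(nO)$ to sections of $\cO(2nO)$, written in the monomial bases. The generic fibre of $W$ has dimension at most $n$, hence codimension at least $n=g-1\geq2$. In particular $\#W(\F_p)=O(p^{M-2})$.

Let $p$ be large and suppose that $t\bmod p\notin W(\F_p)$. Then $f_t$ is not a square in $\overline\F_p(E)$, because a square root would be a section of $\cO(nO)$. So $w^2=f_t$ defines a geometrically irreducible curve of geometric genus at most $g$ over $\F_p$. By Weil's bound there is an affine point of $E(\F_p)$ at which $f_t$ is a non-zero square. By Hensel's lemma, $C_{a,b,t}(\Q_p)$ is non-empty.

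Fix $p_0$ so large that this applies to all $p>p_0$, and that
$$
\prod_{p>p_0}\big(1-\#W(\F_p)p^{-M}\big)\geq\tfrac12.
$$
Impose the conditions $t_M>0$ and $t_M\equiv1\pmod{8\prod_{p\leq p_0}p}$. They define a set of density $c>0$. The fibre of $C_{a,b,t}$ over $O$ is given by $w^2=t_M$, so it has points over $\mathbb R$ and over $\Q_p$ for $p\leq p_0$.

For any $p_1$, the elements of this set that avoid $W$ modulo all primes in $(p_0,p_1]$ have density at least $c/2$. By Ekedahl's sieve (\cite{ek}, \cite[Lemma 21]{ps}), the upper density of the $t$ that lie on $W$ modulo some prime $p>p_1$ tends to zero as $p_1\to\infty$. So the locally soluble $t$ have lower density at least $c/2$.

(2) It suffices to show that a sieve obstruction $\Sigma$ for $\pi:C\to E$ gives a descent obstruction. Choose $L$ annihilating $E(\F_\p)$ for all $\p\in\Sigma$, and let $s=\#\Sha(E)$. Suppose that $(\pi(Q_v)\bmod sL)_v$ comes from $\xi\in\Sel_{sL}(E)$. The natural map $\Sel_{sL}(E)\to\Sel_L(E)$ induces multiplication by $s$ on $\Sha(E)$. So the image of $\xi$ is the class of a point $P\in E(K)$, and $P\equiv\pi(Q_v)$ modulo $LE(K_v)$ for all $v$. Then $P$ and $\pi(Q_\p)$ have the same reduction at every $\p\in\Sigma$, a contradiction.
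\end{proof}

For the last theorem a crude bound for Selmer groups is sufficient.

\begin{lemma}
\label{lem6}
Let $H\geq3$ and $E=E_{a,b}$ with $|a|\leq H^2$, $|b|\leq H^3$. Then $\log\#\Sel_\ell(E)\ll\ell^5\log H$ for every prime $\ell$, with an absolute constant.
\end{lemma}

\begin{proof}
Let $F=\Q(E[\ell])$ and $D=[F:\Q]\leq\ell^4$. The field $F$ is Galois over $\Q$, contains the $\ell$-th roots of unity, and is unramified outside $N_1=2\ell|4a^3+27b^2|$. So $\log|d_F|\leq D\log(N_1D)$ by \cite[Proposition 6]{se81}. Every ideal class of $F$ contains an ideal of norm at most $|d_F|^{1/2}$. Hence the class number satisfies $h_F\leq|d_F|\zeta_F(2)\leq2^D|d_F|$.

Let $S$ be the set of places of $F$ that are infinite or divide $N_1$. Then $\#S\ll D\log N_1$. The kernel of the restriction map
$$
H^1(\Q,E[\ell])\longrightarrow H^1(F,E[\ell])\cong(F^\times/F^{\times\ell})^2
$$
is $H^1(\Gal(F/\Q),E[\ell])$, of order at most $\ell^{2D}$. Selmer classes are unramified outside $S$, so their images have valuations divisible by $\ell$ outside $S$. By the $S$-unit theorem, at most $\ell^{\#S}h_F$ elements of $F^\times/F^{\times\ell}$ have this property. Therefore
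$$
\log\#\Sel_\ell(E)\leq2(D+\#S)\log\ell+2\log h_F\ll\ell^4\log\ell\,\log(\ell H),
$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
Let $H$ be large, and put $z=(\log H)^5$ and $L=L(z,z^{1/10})$. Then $H\geq z^2$ and $X\geq4^z$. Take a pair $(a,b)$ which is not exceptional in Lemma \ref{lem4}. Write $E=E_{a,b}$, and let $\cP$ be its set of useful primes.

We have $\#\Sel_L(E)=\#(E(\Q)/LE(\Q))\cdot\#\Sha(E)[L]$, and both factors are submultiplicative in $L$. By \eqref{defL} and Lemma \ref{lem6},
$$
\log\#\Sel_L(E)\ll\log z\sum_{\ell\leq z^{1/10}}\ell^5\log H\ll z^{4/5}\log z.
$$
For $p\in\cP$ the group $E(\F_p)$ is annihilated by $L$, so reduction factors through $E(\Q_p)/LE(\Q_p)$. This gives a homomorphism
$$
\Sel_L(E)\longrightarrow\prod_{p\in\cP}E(\F_p),
$$
whose image $I$ satisfies $\log\#I\leq z^{9/10}$.

Let $t$ have the property in Lemma \ref{lem5} for this $I$. Then $\Delta(a,b,t)\neq0$, so $C_{a,b,t}$ is smooth. Suppose that $(Q_v)$ is an adelic point of $C_{a,b,t}$ such that $(\pi(Q_v)\bmod L)_v$ comes from $\xi\in\Sel_L(E)$, and let $\gamma\in I$ be the image of $\xi$. For every $p\in\cP$ with $p\nmid\Delta(a,b,t)$, the reduction of $Q_p$ is a point of $C_{a,b,t}(\F_p)$ above $\gamma_p$. This contradicts the choice of $t$.

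Hence there is a descent obstruction for all but a proportion $O((\log z)^2/z)$ of the triples in $\mathcal B(H,X)$, and this proportion tends to zero as $H\to\infty$.
\end{proof}

\end{document}
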